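\documentclass{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\SL}{\mathrm{SL}_2(\R)}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\labelenumi}{(\roman{enumi})}
\numberwithin{equation}{section}

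\begin{document}

\title{The binormal flow of causal curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the periodic initial value problem for the binormal flow
\[ X_t=X_x\times X_{xx} \]
in three-dimensional Minkowski space with no regularity assumption on the initial curve. The flow of smooth timelike curves has a unique continuous extension to all periodic causal curves of positive length, where curves converge if they converge locally uniformly together with their periods and lengths. Consequently, Schr\"odinger maps from the circle into the hyperbolic plane have well-defined limits, up to translation, for all integrable data. We also prove the Talbot effect for periodic polygons with commensurable timelike sides.
\end{abstract}

\maketitle

\section{Introduction}

One of the oldest geometric evolution equations is the binormal flow
\begin{align}\label{eqBF}
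 X_t=X_x\times X_{xx}
\end{align}
of a curve parametrized by arc length. In Euclidean space it models a thin vortex filament. For timelike curves in Minkowski space, the unit tangent $u=X_x$ is a Schr\"odinger map into the hyperbolic plane $\mathbb{H}^2$, that is,
\begin{align}\label{eqSM}
 u_t=u\times u_{xx}.
\end{align}
Hasimoto's transformation \cite{ha72} turns the flow into the cubic nonlinear Schr\"odinger equation for a potential $q$ made from curvature and torsion. This equation is focusing in the first geometry and defocusing in the second \cite{di98}. Scaling singles out $u\in H^{1/2}$, or $q\in H^{-1/2}$, as the critical regularity.

The natural conserved quantity of~\eqref{eqBF} is the length, which lies half a derivative below this threshold. One is thus led to ask: {\em Does the binormal flow make sense for every curve of finite length? Do the evolutions of smooth approximations converge, at least when the curve is a polygon?} On the circle, the Schr\"odinger equation is well-posed in $L^2$ by \cite{bo93} and, after renormalization, in the Fourier--Lebesgue spaces $\mathcal{F}L^p$ with finite $p$ by \cite{grhe08, ohwa20}. On the line it is well-posed in $H^s$ for $s>-1/2$ by \cite{hkv24}. None of these spaces contains the Dirac mass produced by a corner. Very recently, a flow has been constructed for white noise on the circle \cite{wn26}, but this concerns almost every datum of one particular law. V.\ Banica and L.\ Vega \cite{bave20} constructed evolutions of non-periodic polygonal lines whose curvature angles decay at infinity.

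For general closed curves in Euclidean space, R.\ Jerrard and D.\ Smets \cite{jesm15} introduced generalized solutions and proved that they are unique as long as a smooth solution exists. They also found that continuous dependence of the tangent in $L^2$ should only be expected up to translations \cite{jesm12}. The evolution of a regular polygon has been computed at rational times, in Euclidean space in \cite{hove14} and in Minkowski space in \cite{hkv22}, but these computations assume uniqueness. To the best of our knowledge, the questions above have remained open for periodic curves in both geometries.

The aim of this article is to answer them for periodic curves in Minkowski space. We show that the flow extends continuously to {\em all} periodic causal curves of positive length (Theorem~\ref{thmMain}). The guiding idea is due to J.\ Eckhardt and A.\ Kostenko \cite{ek16}. They enlarge a class of spectral problems until it is closed, reparametrize it as a trace normed canonical system, and then apply L.\ de Branges' inverse theorem. The integrated Hamiltonian in their construction is a causal curve, written as a graph over a null coordinate. We take these curves, null arcs included, as the phase space of~\eqref{eqBF}. They are introduced in Section~\ref{secPre} and related to the Lax pair in Section~\ref{secDE}. Section~\ref{secRig} contains a two-sided version of de Branges' uniqueness theorem, whose proof is modeled on that of his ordering theorem \cite{dB68}. In Section~\ref{secHarm} we show that convergence of the lengths alone controls the harmonic functions which govern the time evolution. The main result follows in Section~\ref{secIVP}, and Section~\ref{secPoly} deals with polygons. The results we quote about canonical systems and entire functions are stated in Appendix~\ref{app}.

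Our description of the time evolution by Abelian integrals and Green's functions comes from finite-gap theory \cite{bbeim94}. It has been extended to infinitely many gaps in \cite{soyu97, evy19, bly22} under hypotheses on the spectrum such as the direct Cauchy theorem, which we do not need. As applications, we obtain limits of Schr\"odinger maps for all data in $L^1$ (Corollary~\ref{corSM}) and prove that polygons reappear at the times predicted in \cite{hkv22} (Theorem~\ref{thmTalbot}). Two limitations should be stated. The method rests on self-adjointness and says nothing about the Euclidean case. Moreover, our solutions are the unique limits of smooth solutions, and we make no claim of uniqueness among distributional solutions.

\section{Preliminaries}\label{secPre}

We identify Minkowski space with the real symmetric $2\times2$ matrices by
\[
 X=\begin{pmatrix}X_0+X_1&X_2\\X_2&X_0-X_1\end{pmatrix},\qquad \det X=X_0^2-X_1^2-X_2^2 .
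\]
The future causal vectors are then the non-negative definite matrices, and $\mathbb{H}^2$ consists of those with determinant one. The vector product is
\[
 X\times X'=\tfrac12(X'JX-XJX'),\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
By an isometry we mean a map $\cA X=A^{-T}XA^{-1}+X_\ast$ with $A\in\SL$ and symmetric $X_\ast$.

A {\em causal curve} $\Gamma$ is the range of a locally absolutely continuous function $\gamma$ on $\R$ with $\tr\gamma(s)=s$ and $H=\gamma'\geq0$. Note that all such functions have a common Lipschitz constant. The length (or proper time) of an arc is $\int\sqrt{\det H}\,ds$.

\begin{definition}
The set $\cC$ consists of all pairs of a causal curve $\Gamma$ and an isometry $\cA$ with $\cA\Gamma=\Gamma$ such that $\cA\gamma(0)=\gamma(s_1)$ for some $s_1>0$ and
\[ L=\int_0^{s_1}\sqrt{\det H(s)}\,ds>0. \]
A sequence converges in $\cC$ if $\gamma_n\to\gamma$ locally uniformly, $\cA_n\to\cA$ and $L_n\to L$.
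\end{definition}

This convergence is metrizable. We usually suppress $\cA$ and call $\Gamma\in\cC$ {\em smooth} if $H$ is smooth and $\det H>0$ everywhere. Since~\eqref{eqBF} is invariant under dilation of space by $c$ and of time by $c^2$, we may and will assume in all proofs that $L=1$.

We denote by $\cN$ the space of differences of non-negative harmonic functions on the upper half-plane $\C_+$. Every $\chi\in\cN$ has a representation
\begin{align}\label{eqPoisson}
 \chi(z)=\tau(\chi)\im z+\int_\R\frac{\im z}{|\lambda-z|^2}\,d\mu(\lambda),\qquad \tau(\chi)=\lim_{\eta\to\infty}\frac{\chi(\I\eta)}{\eta},
\end{align}
with a real measure $\mu$. In particular, non-negative harmonic functions which are uniformly bounded at one point are bounded in $L^1$ of every half-disc. A zero-free analytic function $f$ on $\C_+$ is of bounded type if and only if $\log|f|\in\cN$. If $m:\C_+\to\C_+$ is analytic (a Herglotz--Nevanlinna function), then $\log|m|\in\cN$ with $\tau(\log|m|)=0$, and $\log^+|m|$ is dominated by the harmonic function $\log|m+\I|$.

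\section{The basic differential equation}\label{secDE}

Fix $\Gamma\in\cC$ and a base point $\gamma(s_\ast)$ on it. Let $Y$ solve the canonical system
\begin{align}\label{eqCS}
 Y'=-zJHY,\qquad Y(s_\ast,z)=I.
\end{align}
With a dot denoting the derivative in $z$, we have $Y(s,0)=I$ and
\begin{align}\label{eqSymY}
 J\dot Y(s,0)=\gamma(s)-\gamma(s_\ast).
\end{align}
Let $m_\pm$ be the Weyl--Titchmarsh functions of the two half-lines (see Appendix~\ref{app}) and set
\[
 \psi_\pm=\begin{pmatrix}1\\ \mp m_\pm\end{pmatrix},\qquad \Psi=(\psi_+,\psi_-),\qquad W=\det\Psi=m_++m_- .
\]

The monodromy matrix is $M(z)=A^{-1}Y(s_\ast^+,z)$, where $\gamma(s_\ast^+)=\cA\gamma(s_\ast)$. Its half trace $\Delta$ does not depend on the base point. Floquet theory applies as usual, because $A$ preserves the form $\xi^\ast J\xi$ and $\det H>0$ on a set of positive measure. Thus, for $z\in\C_+$,
\[
 M(z)\psi_\pm(z)=\E^{\pm\I p(z)}\psi_\pm(z),\qquad \cos p=\Delta,\qquad v=\im p>0 .
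\]
The function $v$ extends continuously to $\C$, is even in $\im z$, and is harmonic off its zero set $\Sigma=\{z\,|\,\Delta(z)\in[-1,1]\}\subseteq\R$. By Theorem~\ref{thmCS}~(iv), we have $\tau(v)=L$.

We recall the standard properties of the quasi-momentum $p$; see \cite{maos75}. It is continuous up to $\R$ and satisfies $\re p'\geq0$. The set $\Sigma$ is a locally finite union of non-degenerate closed intervals. The components of $\R\backslash\Sigma$ are called gaps, and their endpoints are simple zeros of $\Delta^2-1$. The map $p$ is conformal from $\C_+$ onto $\C_+$ minus vertical slits $[p_k,p_k+\I h_k]$, one for each gap, where the $p_k$ are distinct and differ by multiples of $\pi$. The functions $m_\pm$ are meromorphic off $\Sigma$. Apart from a discrete set, their boundary values on $\Sigma$ are non-real and $\psi_-$ is the complex conjugate of $\psi_+$ there.

\begin{definition}
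A real entire matrix function $T$ with $\det T=1$ {\em intertwines} two curves $\Gamma$ and $\tilde\Gamma$ with base points if $T\psi_\pm=f_\pm\tilde\psi_\pm$ on $\C_+$ for scalar functions $f_\pm$. Its {\em exponent} is the harmonic function $\Lambda_T=\log|f_+/f_-|$.
\end{definition}

In this situation the functions $f_\pm=T_{11}\mp T_{12}m_\pm$ have no zeros, and
\begin{align}\label{eqT}
 T=\tilde\Psi\begin{pmatrix}f_+&0\\0&f_-\end{pmatrix}\Psi^{-1},\qquad f_+f_-=\frac{W}{\tilde W}.
\end{align}
Exponents add under composition. The matrix $Y(s,\cdot\,)$ intertwines $\Gamma$ with the same curve based at $\gamma(s)$, and its exponent is in $\cN$. A constant $K\in\SL$ intertwines $\Gamma$ with its image under $X\mapsto K^{-T}XK^{-1}$; here $\Lambda_K\in\cN$ and $\tau(\Lambda_K)=0$. Hence moving the base point by one period has an exponent with $\tau=-2L$.

Now let $\Gamma$ be smooth. A parallel frame transforms~\eqref{eqCS}, up to a real shift of $z$, into the Zakharov--Shabat system with a smooth periodic potential $q$, and~\eqref{eqBF} into the defocusing cubic Schr\"odinger equation \cite{ha72, zata79, di98}. So there is a unique global smooth solution $X$ of~\eqref{eqBF} with $\det X_x=1$ and $X(x+1,t)=\cA X(x,t)$ that starts at $\Gamma$, with $X(0,0)$ the base point. We call the resulting motion of curves the {\em classical flow}.

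With $S=-JX_x$ we have $S^2=-I$ and $-JX_t=SS_x$. Therefore the system
\begin{align}\label{eqLax}
 F_x=zSF,\qquad F_t=(zSS_x-2z^2S)F,\qquad F(0,0,z)=I,
\end{align}
is compatible. Its solution satisfies $F(x,t,0)=I$ and Sym's formula \cite{sy85}
\begin{align}\label{eqSym}
 J\dot F(x,t,0)=X(x,t)-X(0,0).
\end{align}
Since $F(x+1,t,z)=AF(x,t,z)M(z)$, the curve at time $t$ with base point $X(x,t)$ has the monodromy matrix $FMF^{-1}$. Thus $\Delta$ is conserved and $F(x,t,\cdot\,)$ intertwines the two curves. We call a smooth curve {\em finite-gap} if it has only finitely many gaps.

\begin{lemma}\label{lemDense}
Finite-gap curves are dense in $\cC$. Every smooth curve is a limit of finite-gap curves whose classical evolutions converge to its own.
\end{lemma}

\begin{proof}
Finite-gap potentials are smooth and dense in every Sobolev space $H^k$, $k\in\N$, on the circle \cite{grka14}. The Schr\"odinger flow is continuous on these spaces \cite{bo93}. This proves the second claim, and it remains to approximate any $\Gamma\in\cC$ by smooth curves.

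Inscribe $\cA$-invariant polygons whose mesh tends to zero. Their Hamiltonians are local means of $H$ and converge almost everywhere, so their lengths converge to $L$. In particular, they have a timelike side. If a timelike side is followed by a null side, moving the common vertex (and its images under powers of $\cA$) slightly back along the former makes both timelike. After finitely many steps all sides are timelike, and we round off the corners.
\end{proof}

For a finite-gap curve, let $G$ be the Green's function of $\C\backslash\Sigma$. Let $w^\circ$ be the imaginary part of the normalized Abelian integral of the second kind with principal part $z^2$. It is continuous on $\C$, even in $\im z$, harmonic off $\Sigma$, zero on $\Sigma$, and $w^\circ(z)=\im z^2+O(1)$ on $\C_+$. The next lemma is the classical formula for the modulus of the Baker--Akhiezer function.

\begin{lemma}\label{lemBA}
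For a finite-gap curve there is a real function $c$ such that, for all $x$, $t\in\R$ and $K\in\SL$, the exponent of $KF(x,t,\cdot\,)$ equals
\[
 4t\,w^\circ-2(x+c(t))\,v+\sum\nolimits_j\pm G(\,\cdot\,,\mu_j),
\]
where each gap contains at most four of the points $\mu_j$, counted with multiplicity.
\end{lemma}

\begin{proof}
The quotient $f_+/f_-$ is meromorphic off $\Sigma$ and unimodular on $\Sigma$. Its zeros and poles come from the simple poles of $m_\pm$ and $\tilde m_\pm$ in the gaps. Each of these four functions has at most one pole per gap, since otherwise the Herglotz--Nevanlinna function $W$ or $\tilde W$ would vanish in a gap, where the two eigenvectors are independent.

Near infinity, the Weyl--Titchmarsh function $m_+$ at the point $X(x,t)$ continues from $\C_+$ across $\Sigma$, as $-m_-$, with values in $\C_+$. It is therefore analytic at infinity with a value in $\C_+$, and by Cauchy's formula its Laurent coefficients are smooth in $(x,t)$. Dividing the first equation in~\eqref{eqLax} by $z$ shows that $\psi_+(\infty)$ is an eigenvector of $S$, necessarily for the eigenvalue $\I$. For $K=I$, it follows from~\eqref{eqLax} that
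\[ \partial_x\log f_+=\I z+O(1),\qquad \partial_t\log f_+=-2\I z^2+O(z). \]
As $f_-$ is the conjugate of $f_+$ on $\Sigma$, we get
\[ \log(f_+/f_-)=-4\I tz^2+2\I(x+c(t))z+O(1) \]
with real $c(t)$. The matrix $K$ affects only the $O(1)$ term. Hence the difference between the exponent and the claimed expression is bounded, harmonic off $\Sigma$ and zero on $\Sigma$, so it vanishes.
\end{proof}

\section{A two-sided uniqueness theorem}\label{secRig}

The following result says that an intertwining matrix of bounded type can only move the base point.

\begin{theorem}\label{thmRig}
Suppose that $R$ intertwines $\Gamma$, $\tilde\Gamma\in\cC$ with $R(0)=I$ and $\Lambda_R\in\cN$. Then $R=Y(s_0,\cdot\,)$ for some $s_0\in\R$, and $\tilde\Gamma$ is the image of $\Gamma$ under the translation that takes $\gamma(s_0)$ to the base point of $\tilde\Gamma$.
\end{theorem}

\begin{proof}
Moving the base points replaces $R$ by $\tilde YRY^{-1}$ and preserves the hypotheses. It suffices to find base points for which $R=I$. Indeed, then $\tilde m_\pm=m_\pm$, so the Hamiltonians agree on both sides by Theorem~\ref{thmCS}~(i), and moving back yields the claim. We fix the base point of $\Gamma$ outside of all closed intervals on which $H$ is a constant matrix of rank one. This is possible because $L>0$.

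{\em Two entire functions.} The matrix $\cG=-\psi_-\psi_+^T/W$ equals $\cM+J/2$, where $\cM$ is the symmetric Herglotz--Nevanlinna Weyl matrix of the system on the line. Let $\rho$ be the matrix measure of $\cM$. From~\eqref{eqT} we get $\tilde\cG=R\,\cG R^T$, and so $d\tilde\rho=R\,d\rho\,R^T$ by Stieltjes inversion. The Cauchy--Schwarz inequality shows that the variation of $d\nu=R\,d\rho$ is bounded by $\tr\rho+\tr\tilde\rho$. We may thus define
\[
 Q(z)=\int_\R\Bigl(\frac1{\lambda-z}-\frac{\lambda}{1+\lambda^2}\Bigr)d\nu(\lambda),\qquad P_1=R\,\cG-Q,\qquad P_2=R\,\cG^T-Q .
\]
As $(R(z)-R(\lambda))/(\lambda-z)$ is entire in $z$, the functions $P_1$ and $P_2$ are real entire, and $P_1-P_2=RJ$. They are of bounded type in $\C_+$, because $R$ is by~\eqref{eqT}. Since
\begin{align}\label{eqRG}
 R\,\cG=-\frac{f_-}{W}\,\tilde\psi_-\psi_+^T,\qquad R\,\cG^T=-\frac{f_+}{W}\,\tilde\psi_+\psi_-^T,
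\end{align}
we have $\|R\,\cG\|\,\|R\,\cG^T\|=\|\cG\|\,\|\tilde\cG\|$. Each of $\cG$, $\tilde\cG$ and $Q$ is bounded by a multiple of $(1+|z|^2)/|\im z|$, so that
\begin{align}\label{eqMin}
 \min\bigl(\|P_1(z)\|,\|P_2(z)\|\bigr)\leq C\,\frac{1+|z|^2}{|\im z|}.
\end{align}

{\em One of them is affine.} Put $\tau=\tau(\Lambda_R)$ and note that $\eta^{-1}\log|f_\pm(\I\eta)|\to\pm\tau/2$. If $\tau>0$, then~\eqref{eqRG} gives $P_1(\I\eta)=O(\eta)$, and $P_1$ is affine by Theorem~\ref{thmEnt}~(i). If $\tau<0$, the same holds for $P_2$. If $\tau=0$, then both functions have zero exponential type. Take one entry of each, subtract its Taylor polynomial of degree one and divide by $z^2$. By~\eqref{eqMin} and Theorem~\ref{thmEnt}~(ii), one of the two results vanishes. As the entries were arbitrary, $P_1$ or $P_2$ is affine in this case too.

{\em Both are affine for some base point.} Let the base point $\tilde\gamma(s)$ vary and let $I_j$ be the set of all $s$ for which $P_j$ is affine. We have shown that $I_1\cup I_2=\R$. Neither set is empty, since $\tau$ changes by $-2\tilde L$ with each period. Both sets are closed, because for $z\in\C_+$ the second derivative
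\[ \ddot P_1(z)=\frac{d^2}{dz^2}(R\,\cG)(z)-2\int_\R\frac{R(\lambda)\,d\rho(\lambda)}{(\lambda-z)^3} \]
is continuous in $s$, and so is $\ddot P_2(z)$. In fact, $R$ depends continuously on $s$, locally uniformly in the spectral parameter. The tails of the integral are small locally uniformly in $s$, since $\int(1+\lambda^2)^{-1}d|\nu|\leq\tr\im(\cM(\I)+\tilde\cM(\I))$. Hence $I_1$ and $I_2$ have a common point.

For this base point, $R=I+zN$, where $N$ is nilpotent as $\det R=1$. After rotating both systems by the same orthogonal matrix, the only entry of $N$ that can be non-zero is $N_{21}$, so that $\tilde m_\pm=m_\pm\mp N_{21}z$. By Theorem~\ref{thmCS}~(iii) and our choice of base point on $\Gamma$, we have $m_\pm(\I\eta)=o(\eta)$. Since $\tilde m_+$ and $\tilde m_-$ both map $\C_+$ into itself, this forces $N=0$.
\end{proof}

\section{Harmonic functions vanishing on the spectrum}\label{secHarm}

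Let $\Gamma\in\cC$ with $L=1$. For a number $y\geq1$ we write
\[
 \jb{z}=\sqrt{|z|^2+y^2},\qquad \varphi(\lambda)=\frac1{\jb\lambda^2},\qquad \eps=\frac1\pi\int_\R v(\lambda)\varphi(\lambda)\,d\lambda=\frac{v(\I y)}{y}-1 .
\]
Note that $\eps\to0$ as $y\to\infty$. In this section $C$ denotes absolute constants, and we assume that $\eps\leq\eps_0$ for a sufficiently small absolute constant $\eps_0$. After adding a real constant to $p$, we have
\begin{align}\label{eqr}
 r(z):=p(z)-z=\frac1\pi\int_\R v(\lambda)\Bigl(\frac1{\lambda-z}-\lambda\varphi(\lambda)\Bigr)d\lambda .
\end{align}

\begin{lemma}\label{lemFlat}
On the closed upper half-plane, $|r(z)|\leq C\eps^{1/3}\jb z$.
\end{lemma}

\begin{proof}
Let $B\geq y$ and $\theta=\eps^{1/3}$. As $r(\I y)=\I\eps y$ and $|r'(\I\eta)|\leq\eps$ for $\eta\geq y$, we have $|r(\I B)|\leq\eps B$. On the rectangle $|\re z|\leq2B$, $\theta B\leq\im z\leq B$, formula~\eqref{eqr} gives $|r'|\leq C\eps\theta^{-2}$ and hence $|r|\leq C\theta B$.

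Since $\re p'\geq0$, the function $v$ increases with $\im z$, so $v\leq C\theta B$ below this rectangle. By the Cauchy--Riemann equations, the mean of $\re p$ over a horizontal segment of length $\theta B$ therefore changes by at most $C\theta B$ when the segment is lowered from height $\theta B$ to any smaller height. Finally, $\re p$ is non-decreasing on horizontal lines, so its value at a point lies between its means over the two adjacent segments. This gives $|r|\leq C\theta B$ for $|z|\leq B$, and we take $B=\jb z$.
\end{proof}

The next two estimates rest on a maximum principle for quotients by $v$.

\begin{lemma}\label{lemHopf}
Let $U$ be continuous near $\R$, even in $\im z$, harmonic off $\Sigma$ and zero on $\Sigma$. Then $\kappa=U/v$ extends continuously to the closure of the gaps. At every point $a$ of this closure,
\[ U(a+\I\eta)-\kappa(a)v(a+\I\eta)=o(\eta),\qquad\eta\downarrow0 . \]
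\end{lemma}

\begin{proof}
Inside a gap, $U-\kappa(a)v$ is smooth, even in $\eta$ and zero at $a$. Near an endpoint $a$, reflection shows that $U$ and $v$ are real parts of odd power series with real coefficients in $\sqrt{\pm(z-a)}$. The first coefficient for $v$ is not zero. Hence $\kappa$ is continuous at $a$ and $U-\kappa(a)v=O(|z-a|^{3/2})$.
\end{proof}

For $\alpha\in\R$, let $\cW_\alpha$ be the set of continuous functions $w$ on $\C$ which are even in $\im z$ and harmonic off $\Sigma$, satisfy $|w|\leq N\jb\lambda v$ on $\R$ for some $N$, and obey
\begin{align}\label{eqW}
 w(z)=\alpha\im z^2+\frac{\im z}{\pi}\int_\R w(\lambda)\Bigl(\frac1{|\lambda-z|^2}-\varphi(\lambda)\Bigr)d\lambda,\qquad z\in\C_+ .
\end{align}
For $v$ itself, \eqref{eqW} holds with $(1+\eps)\im z$ in place of $\alpha\im z^2$. Hence, for a finite-gap curve, $w^\circ$ plus a suitable multiple of $v$ belongs to $\cW_1$.

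\begin{lemma}\label{lemW}
Every $w\in\cW_\alpha$ satisfies $|w(\lambda)|\leq24|\alpha|\jb\lambda v(\lambda)$ on $\R$. In particular, $\cW_0=\{0\}$ and $\cW_1$ has at most one element.
\end{lemma}

\begin{proof}
Put $\kappa=w/v$ and let $N$ be the supremum of $|\kappa(\lambda)|/\jb\lambda$ over the gaps. We may assume that $N>0$. After possibly changing the sign of $w$, there is a point $a_0$ in a gap with $\kappa(a_0)\geq NB/2$, where $B=\jb{a_0}$. Since $\kappa(\lambda)\leq N(B+|\lambda-a_0|)$, the function $\kappa(\lambda)-N(\lambda-a_0)^2/B$ attains its maximum over the closure of the gaps at a point $a$ with $|a-a_0|\leq2B$. Writing $d=\lambda-a$, we get
\begin{align}\label{eqTouch}
 \kappa(a)\geq\frac{NB}2,\qquad |a|\leq3B,\qquad \kappa(\lambda)-\kappa(a)\leq\beta d+\frac{N}{B}\,d^2
\end{align}
on the gaps, where $|\beta|\leq4N$. By Lemma~\ref{lemHopf} and the representations of $w$ and $v$,
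\begin{align}\label{eqKappa}
 \kappa(a)=2\alpha a+\lim_{\eta\downarrow0}\frac1\pi\int_\R v(\lambda)\Bigl(\frac{\kappa(\lambda)-\kappa(a)}{d^2+\eta^2}-\kappa(\lambda)\varphi(\lambda)\Bigr)d\lambda .
\end{align}

Split $(d^2+\eta^2)^{-1}=k_\eta+(d^2+B^2)^{-1}$. For $\eta<B$ we have $0\leq d^2k_\eta\leq B^2/(d^2+B^2)$. Moreover, $\jb\lambda^2\leq19(d^2+B^2)$. By~\eqref{eqTouch} and~\eqref{eqr}, the part of the integral term that contains $k_\eta$ is at most
\[
 \beta\,\re\bigl(r(a+\I\eta)-r(a+\I B)\bigr)+19NB\eps\leq CNB\eps^{1/3}.
\]
In the remaining part we drop the non-positive term $-\kappa(a)/(d^2+B^2)$ and use
\[
 |\kappa(\lambda)|\,\Bigl|\frac1{d^2+B^2}-\varphi(\lambda)\Bigr|\leq N\jb\lambda\,\frac{6B|\lambda|+10B^2}{d^2+B^2}\,\varphi(\lambda)\leq CNB\varphi(\lambda).
\]
Altogether, $NB/2\leq6|\alpha|B+CNB\eps^{1/3}$, and so $N\leq24|\alpha|$ if $\eps_0$ is small.
\end{proof}

\begin{lemma}\label{lemGreen}
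For a finite-gap curve, $G(\I y,\lambda)\leq2y\,v(\lambda)\varphi(\lambda)$ on $\R$.
\end{lemma}

\begin{proof}
On $\C_+$, the function $U=G(\,\cdot\,,\I y)+G(\,\cdot\,,-\I y)$ is the sum of $\log|(z+\I y)/(z-\I y)|$ and the Poisson integral of its boundary values $2G(\I y,\lambda)$. Put $\kappa=U/v$ and let $\kappa/\varphi$ attain its maximum $N$ over the closure of the gaps at $a$. With $d=\lambda-a$ we have
\[ \kappa(\lambda)-\kappa(a)\leq N(\varphi(\lambda)-\varphi(a))\leq-2Na\varphi(a)\,d\,\varphi(\lambda). \]
Partial fractions and~\eqref{eqr} give
\[ \frac1\pi\int_\R\frac{v(\lambda)\varphi(\lambda)}{\lambda-z}\,d\lambda=\frac{r(z)-\eps z}{z^2+y^2}. \]
Using Lemma~\ref{lemHopf} as in~\eqref{eqKappa}, and then Lemma~\ref{lemFlat}, we find
\begin{align*}
 N\varphi(a)&=2y\varphi(a)+\lim_{\eta\downarrow0}\frac1\pi\int_\R v(\lambda)\frac{\kappa(\lambda)-\kappa(a)}{d^2+\eta^2}\,d\lambda\\
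 &\leq2y\varphi(a)+2N|a|\varphi(a)^2\,|r(a)-\eps a|\leq\bigl(2y+CN\eps^{1/3}\bigr)\varphi(a).
\end{align*}
Hence $N\leq4y$.
\end{proof}

We also need a uniform version of Widom's condition. The comparison of slit heights with a Dirichlet integral in its proof is in the spirit of \cite{kako95}.

\begin{lemma}\label{lemWidom}
For a finite-gap curve, the sum over all gaps of the maximum of $G(\I y,\cdot\,)$ on the gap is at most $Cy$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemFlat}, $\jb{p(z)}$ and $\jb z$ differ by at most a factor of two, and $h_k\leq\jb{p_k}$. In view of Lemma~\ref{lemGreen}, it thus su��ices to show that $\sum_kh_k\jb{p_k}^{-2}\leq C$.

Write $z=\lambda+\I\eta$ and consider $g=\max(v-2\eta,0)$ on $\C_+$. This function has bounded support and finite Dirichlet integral. By Lemma~\ref{lemFlat}, it vanishes for $\eta\geq\jb\lambda/4$, so $\int g^2d\eta\leq\frac1{16}\jb\lambda^2\int|\nabla g|^2d\eta$. On the gaps we have $\partial_\eta(v-2\eta)=-2$, and $g=0$ on $\Sigma$. Green's formula and $|\varphi'|\leq2\varphi^{3/2}$ now give
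\[
 \iint|\nabla g|^2\varphi(\lambda)=2\pi\eps-\iint g\,\partial_\lambda g\,\varphi'(\lambda)\leq2\pi\eps+\frac12\iint|\nabla g|^2\varphi(\lambda).
\]
Thus the left-hand side is at most $4\pi\eps$.

The rectangles $(p_k,p_k+\pi)\times(0,h_k)$ are disjoint and lie in the range of $p$. On the left side of each, $g\circ p^{-1}$ is equal to the height. By the trace and Poincar\'e inequalities, its Dirichlet integral over each horizontal slice of height one is therefore at least $1/C$. On the preimage of the $k$-th rectangle we have $\varphi(\lambda)\geq\jb{p_k}^{-2}/C$. Conformal invariance yields $\sum_k\lfloor h_k\rfloor\jb{p_k}^{-2}\leq C\eps$, and it remains to note that $\sum_k\jb{p_k}^{-2}\leq C$.
\end{proof}

\begin{proposition}\label{propW}
Suppose that finite-gap curves $\Gamma_n$ converge to $\Gamma$ in $\cC$, all with length one, and that $\eps<\eps_0$ for $\Gamma$. Then $\cW_1$ contains exactly one function $w$. For large $n$, the corresponding functions $w_n$ of $\Gamma_n$ are locally uniformly bounded on $\C$, and they converge to $w$ on $\C_+$.
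\end{proposition}

\begin{proof}
By Theorem~\ref{thmCS}~(ii), we have $v_n\to v$ locally uniformly. Since the lengths agree, this gives $\eps_n\to\eps$, and then $v_n\varphi\to v\varphi$ in $L^1(\R)$ by Scheff\'e's lemma. For large $n$, Lemma~\ref{lemW} shows that $|w_n|\leq24\jb\lambda v_n$ on $\R$. The kernel in~\eqref{eqW} is $O(|\lambda|^{-3})$, so the $w_n$ are locally uniformly bounded on $\C$.

Any subsequence thus has a further one that converges locally uniformly off $\Sigma$ to a harmonic function $w$. On $\Sigma$ it tends to zero, and we set $w=0$ there. Then $|w|\leq24\jb\lambda v$ on $\R$, so $w$ is continuous on $\R$. Equation~\eqref{eqW} passes to the limit by uniform integrability, and it shows that $w$ is continuous on $\C$. Hence $w\in\cW_1$, and Lemma~\ref{lemW} shows that the limit is unique.
\end{proof}

\section{The initial value problem}\label{secIVP}

We can now prove our main result.

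\begin{theorem}\label{thmMain}
There is a unique continuous map
\[ \Phi:\R\times\cC\to\cC,\qquad(t,\Gamma)\mapsto\Phi_t\Gamma, \]
that agrees with the classical flow on smooth curves. It satisfies $\Phi_{t+t'}=\Phi_t\Phi_{t'}$ and preserves the isometry $\cA$, the length $L$ and the function $\Delta$.
\end{theorem}

\begin{proof}
Let $\Gamma\in\cC$ and $t\in\R$. Take finite-gap curves $\Gamma_n\to\Gamma$ and times $t_n\to t$, and let $\tilde\Gamma_n$ be the classical evolution of $\Gamma_n$ at time $t_n$. We claim that $\tilde\Gamma_n$ converges in $\cC$. By scaling, all lengths may be taken to be one. We use the base points $\gamma_n(0)$, choose the signs of $A_n$ so that $A_n\to A$, and fix $y$ with $\eps<\eps_0$ for $\Gamma$. In what follows, $n$ is large.

{\em Compactness.} By Lemmas~\ref{lemBA} and~\ref{lemWidom}, we can choose $x_n\in\R$ such that $T_n=F_n(x_n,t_n,\cdot\,)$ has the following property. For every $K\in\SL$ there is a non-negative harmonic function $h$ with
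\begin{align}\label{eqExp}
 |\Lambda_{KT_n}-4t_nw_n|\leq h\quad\text{on }\C_+,\qquad h(\I y)\leq Cy .
\end{align}

Let $\hat m_{n,\pm}$ be the Weyl--Titchmarsh functions of the image of $\tilde\Gamma_n$ under $K$, where $\tilde\Gamma_n$ is based at $X_n(x_n,t_n)$. The matrix $K$ acts by the same M\"obius transformation on $\hat m_{n,+}(\I y)$ and $-\hat m_{n,-}(\I y)^\ast$. We can therefore choose $K=K_n$ such that $\hat m_{n,+}(\I y)=\I$ and $|\hat m_{n,-}(\I y)|\leq1$, which gives $1\leq|\hat W_n(\I y)|\leq2$. The values $m_{n,\pm}(\I y)$ converge to points of $\C_+$. Now insert~\eqref{eqExp} into~\eqref{eqT}, and apply $\log^+|m|\leq\log|m+\I|$ to $m_{n,\pm}$, $\hat m_{n,\pm}$, $-1/W_n$ and $-1/\hat W_n$. This gives
\[
 0\leq\log\|K_nT_n\|\leq2|t_n||w_n|+h_n\quad\text{on }\C_+,
\]
with non-negative harmonic functions $h_n$ for which $h_n(\I y)$ is bounded.

The subharmonic functions $\log\|K_nT_n\|$ are even in $\im z$. By Proposition~\ref{propW} and the last estimate, they are bounded in $L^1$ of every disc. So $K_nT_n$ is locally uniformly bounded on $\C$. Evaluating at zero shows that $K_n$ is bounded, and hence so is $K_n^{-1}$. It follows that $T_n$ is locally uniformly bounded as well.

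Pass to a subsequence along which $T_n\to T$. By~\eqref{eqSym}, the base points of $\tilde\Gamma_n$ converge to $\gamma(0)+J\dot T(0)$. By the Arzel\`a--Ascoli theorem, we may assume that $\tilde\Gamma_n$ converges locally uniformly to a causal curve $\tilde\Gamma$ through this point, which is invariant under $\cA$. Its monodromy matrix is $TMT^{-1}$ by Theorem~\ref{thmCS}~(ii), so it has the same function $\Delta$ as $\Gamma$. By Theorem~\ref{thmCS}~(iv), its length is one. Thus $\tilde\Gamma_n\to\tilde\Gamma$ in $\cC$. Moreover, $T$ intertwines $\Gamma$ and $\tilde\Gamma$. Passing to the limit in~\eqref{eqExp} with $K=I$, we obtain
\begin{align}\label{eqLimit}
 T(0)=I,\qquad\Lambda_T-4tw\in\cN .
\end{align}

{\em Uniqueness of the limit.} Suppose that another subsequence leads to $T'$ and $\tilde\Gamma'$. The function $w$ is the same for both, by Proposition~\ref{propW}. Hence $R=T'T^{-1}$ intertwines $\tilde\Gamma$ and $\tilde\Gamma'$ with $R(0)=I$ and $\Lambda_R\in\cN$. By Theorem~\ref{thmRig}, we have $R=\tilde Y(s_0,\cdot\,)$, and $\tilde\Gamma'$ is the translate of $\tilde\Gamma$ that takes $\tilde\gamma(s_0)$ to the base point of $\tilde\Gamma'$. The two base points differ by
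\[ J\dot T'(0)-J\dot T(0)=J\dot R(0). \]
So~\eqref{eqSymY} shows that the base point of $\tilde\Gamma'$ is $\tilde\gamma(s_0)$. The translation is thus trivial and $\tilde\Gamma'=\tilde\Gamma$, which proves the claim.

{\em Conclusion.} Interlacing two sequences shows that the limit depends only on $t$ and $\Gamma$, and we call it $\Phi_t\Gamma$. It is defined on all of $\R\times\cC$ by Lemma~\ref{lemDense}, and it is continuous by a diagonal argument. The same lemma shows that $\Phi$ extends the classical flow and is the only continuous extension. The group law and the conservation laws carry over from finite-gap curves by continuity.
\end{proof}

In terms of the tangent, a change of base point is a translation in $x$. This leads to the following statement about Schr\"odinger maps.

\begin{corollary}\label{corSM}
Let $u_0:\R/\Z\to\mathbb{H}^2$ be integrable, and let $u_n$ be smooth periodic solutions of~\eqref{eqSM} with $u_n(\,\cdot\,,0)\to u_0$ in $L^1$. For every $t\in\R$ there are $x_n\in\R$ such that $u_n(\,\cdot\,+x_n,t)$ converges in measure to an integrable map into $\mathbb{H}^2$. Up to translation, this map depends only on $u_0$ and $t$.
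\end{corollary}

\begin{proof}
The primitives of $u_n(\,\cdot\,,0)$ that vanish at zero are curves which converge in $\cC$, the isometries being translations. By Theorem~\ref{thmMain}, their evolutions at time $t$ converge in $\cC$ to a curve that depends only on $u_0$ and $t$. Let $H_n$ and $H$ be the Hamiltonians of these evolved curves. Then $H_n\to H$ weakly, and the integrals of $\sqrt{\det H_n}$ over a period converge to that of $\sqrt{\det H}$. The function $\sqrt{\det}$ is strictly concave on the compact convex set of non-negative matrices with trace one. Hence $H_n\to H$ locally in measure.

The proper times $\xi_n(s)=\int_0^s\sqrt{\det H_n}$ converge locally uniformly to $\xi(s)=\int_0^s\sqrt{\det H}$. We have $u_n(\xi_n(s)+x_n,t)=H_n(s)/\sqrt{\det H_n(s)}$ for suitable $x_n$. Define $u$ almost everywhere by $u(\xi(s))=H(s)/\sqrt{\det H(s)}$ where $\det H(s)>0$. It is integrable since $\tr H=1$. Let $\delta$ be the hyperbolic distance truncated at one. For every continuous periodic $\hat u$, the substitution $x=\xi_n(s)$ and dominated convergence give
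\[ \int_0^1\delta(u_n(x+x_n,t),\hat u(x))\,dx\to\int_0^1\delta(u(x),\hat u(x))\,dx . \]
The right-hand side can be made arbitrarily small, which proves the claim.
\end{proof}

\section{Polygons}\label{secPoly}

We finish by showing that the extended flow exhibits the Talbot effect. No symmetry of the polygon is needed apart from periodicity. A straight line counts as a polygon.

\begin{theorem}\label{thmTalbot}
Let $\Gamma\in\cC$ be a polygon with timelike sides, and suppose that $L$ and the lengths of all sides are integer multiples of $\ell>0$. If
\[ t=\frac{k\,\ell L}{4\pi n},\qquad k\in\Z,\quad n\in\N, \]
then $\Phi_t\Gamma$ is a polygon with timelike sides whose lengths are integer multiples of $\ell/n$.
\end{theorem}

\begin{proof}
Let $L=1$ and take a vertex as base point. A segment of length $\ell$ has the transfer matrix $\cos(z\ell)I+\sin(z\ell)S$ with $S^2=-I$. So for $\omega=n\pi/\ell$ we have $M(z+\omega)=\pm M(z)$, and $v$ and $\psi_\pm$ have period $\omega$.

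A shift of the integration variable in~\eqref{eqW} shows that $w(z+\omega)-w(z)$ lies in $\cW_0$ after subtraction of a multiple of $v$. By Lemma~\ref{lemW}, it is a multiple of $v$. Moreover, \eqref{eqW} and dominated convergence give $w(z)=\im z^2+o(|z|^2)$ non-tangentially. By the gradient estimate for harmonic functions, $w(\I\eta+\omega)-w(\I\eta)=2\omega\eta+o(\eta)$. Thus
\begin{align}\label{eqGal}
 w(z+\omega)-w(z)=2\omega\,v(z).
\end{align}

By~\eqref{eqLimit}, some $T$ intertwines $\Gamma$ and $\tilde\Gamma=\Phi_t\Gamma$ with $\Lambda_T=4tw+\chi$ and $\chi\in\cN$. This remains true if we move the base point of $\tilde\Gamma$ to a Lebesgue point of $\tilde H$ with $\det\tilde H>0$, and then apply an isometry so that $\tilde H=I/2$ at this point. Rescaling $s$ and using Theorem~\ref{thmCS}~(ii), we see that $\tilde m_\pm(z)\to\I$ as $z\to\infty$ non-tangentially.

Consider the real entire function $R(z)=T(z+\omega)T(z)^{-1}\tilde M(z)^k$. It satisfies $R(z)\tilde\psi_\pm(z)=r_\pm(z)\tilde\psi_\pm(z+\omega)$ with scalar functions $r_\pm$. Since $4t\omega=k$, equation~\eqref{eqGal} gives
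\[
 \log\Bigl|\frac{r_+(z)}{r_-(z)}\Bigr|=\chi(z+\omega)-\chi(z),\qquad r_+(z)r_-(z)=\frac{\tilde W(z)}{\tilde W(z+\omega)} .
\]
By~\eqref{eqPoisson}, the first expression tends to zero along the imaginary axis, and the second one tends to one. Hence $R$ is of bounded type and bounded on the imaginary axis, so it is constant by Theorem~\ref{thmEnt}~(i). It has the eigenvectors $(1,\mp\I)^T$ and is therefore a rotation.

It follows that $\varsigma=(\tilde m_+-\I)/(\tilde m_++\I)$ satisfies $\varsigma(z+\omega)=\E^{\I\beta}\varsigma(z)$ for some $\beta\in[0,2\pi)$. With $d=\beta/(2\omega)$, this means that
\[ \varsigma(z)=\E^{2\I zd}\,\sigma_0\bigl(\E^{2\I z\ell/n}\bigr), \]
where $\sigma_0$ is analytic on the unit disc and bounded by one. (The singularity at the origin is removable since $\beta<2\pi$.) The function $\sigma_0$ is not a finite Blaschke product, because $\tilde m_+$ has non-real boundary values on $\Sigma$. Schur's algorithm
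\[ \sigma_j(\zeta)=\frac{\alpha_j+\zeta\sigma_{j+1}(\zeta)}{1+\alpha_j^\ast\zeta\sigma_{j+1}(\zeta)},\qquad\alpha_j=\sigma_j(0), \]
therefore produces an infinite sequence with $|\alpha_j|<1$, which determines $\sigma_0$.

Now, attaching a segment of length $d$ with tangent $I$ to the beginning of a half-infinite curve multiplies its function $\varsigma$ by $\E^{2\I zd}$. Applying an isometry composes $\varsigma$ with an automorphism of the disc, and every automorphism arises in this way. So the recursion above describes a timelike polygon whose first side has length $d$ and whose further sides have length $\ell/n$, with a trivial corner whenever $\alpha_j=0$. This polygon has the Weyl--Titchmarsh function $\tilde m_+$. By Theorem~\ref{thmCS}~(i), it coincides with the forward half of $\tilde\Gamma$, and periodicity completes the proof.
\end{proof}

For a regular polygon one can take $L=\ell$. At time $t=\frac{\ell^2}{2\pi}\frac ab$, Theorem~\ref{thmTalbot} then gives at most $b$ sides per period if $b$ is odd, and at most $b/2$ if $b$ is even. These are the numbers found in \cite{hove14, hkv22}.

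\appendix

\section{Canonical systems and entire functions}\label{app}

Here we state the results from the literature on which the proofs depend. A Hamiltonian is a measurable, real, symmetric, non-negative definite $2\times2$ matrix function $H$ on $[0,\infty)$ with trace one which is not almost everywhere equal to $\mathrm{diag}(1,0)$. Let $Y$ solve~\eqref{eqCS} with $s_\ast=0$. The Weyl--Titchmarsh function $m=\lim_{s\to\infty}Y_{11}/Y_{12}$ is characterized by square integrability of $Y(1,-m)^T$ with respect to $H$. For a system on the line, $m_+$ belongs to $H(s_\ast+s)$ and $m_-$ to $DH(s_\ast-s)D$, where $D=\mathrm{diag}(1,-1)$. The following results are due to de Branges; see \cite{dB68, re18} and \cite[Appendix~A]{ek16}.

\begin{theorem}\label{thmCS}
\begin{enumerate}
\item The function $m$ determines $H$ almost everywhere.
\item If the primitives of $H_n$ converge locally uniformly to that of $H$, then $Y_n\to Y$ and $m_n\to m$ locally uniformly.
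\item The limit of $m(\I\eta)/(\I\eta)$ as $\eta\to\infty$ is the length of the maximal initial interval on which $H=\mathrm{diag}(1,0)$ almost everywhere.
\item The function $Y(s,\cdot\,)$ is real entire, of bounded type in $\C_+$, and has exponential type $\int_0^s\sqrt{\det H}$.
\end{enumerate}
\end{theorem}

The first part of the next theorem combines M.\ G.\ Krein's theorem on entire functions of bounded type with the Phragm\'en--Lindel\"of principle \cite{le96}. The second part is \cite[Lemma~8]{dB68}.

\begin{theorem}\label{thmEnt}
\begin{enumerate}
\item A real entire function $P\not\equiv0$ of bounded type in $\C_+$ has exponential type $\limsup_{\eta\to\infty}\eta^{-1}\log|P(\I\eta)|$. If $P(\I\eta)=O(\eta^j)$ as $\eta\to\infty$, then $P$ is a polynomial of degree at most $j$.
\item If $P$ and $Q$ are entire functions of zero exponential type such that $\min(|P(z)|,|Q(z)|)\leq C/|\im z|$ for all non-real $z$, then one of them vanishes identically.
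\end{enumerate}
\end{theorem}

\end{document}
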